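\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\bigO}{\mathcal O}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dn}{\operatorname{dn}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title[Inverse spectral theory for ellipses]{Inverse spectral theory for ellipses of arbitrary eccentricity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ellipses are the basic examples of integrable billiard tables, and it is a long-standing problem to decide whether they are determined by their Laplace spectrum. Existing answers are perturbative: either the eccentricity is small, or the competing domain is close to the ellipse. We prove that a smooth, strictly convex, centrally symmetric domain with the Dirichlet spectrum of an ellipse, of any eccentricity, is congruent to that ellipse. For this we first show that the Marvizi--Melrose invariants are spectral invariants of every smooth strictly convex plane domain, without the non-coincidence condition.
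\end{abstract}

\section{Introduction}

Kac's question \cite{Kac}, whether a plane domain can be recovered from its Dirichlet eigenvalues, has a negative answer for polygons \cite{GWW}. For smooth domains few positive answers are known. The disc is determined by its spectrum, and so are certain ovals defined by variational problems \cite{Wa}. Within classes of symmetric analytic domains, generic members can be told apart \cite{Ze,HZ23}. The natural test case after the disc is the ellipse, for which the following has been proved: (i) ellipses are infinitesimally rigid under smooth deformations preserving both axes of symmetry \cite{HZ12}; (ii) ellipses of sufficiently small eccentricity are determined by their spectrum among all smooth domains \cite{HZ22}; (iii) almost every ellipse is determined by its spectrum among nearby domains \cite{Ko}. The proofs of (ii) and (iii) go through local versions of the Birkhoff conjecture. They give no information when the ellipse is elongated and the competing domain is far from it. This is the case we treat here, for competitors in the following class.

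\begin{definition}
An \emph{oval} is a bounded convex domain $\Omega\subset\R^2$ whose boundary is $\mathcal C^\infty$ and has curvature $\kappa>0$ everywhere. It is \emph{symmetric} if it is invariant under some rotation other than the identity. Two ovals are \emph{isospectral} if they have the same Dirichlet eigenvalues, counted with multiplicity.
\end{definition}

In particular, centrally symmetric ovals are symmetric. Let $T_q$ be the largest perimeter of a convex $q$-gon inscribed in an oval $\Omega$. Such a polygon is a periodic billiard orbit. We shall use three kinds of invariants of $\Omega$:
\begin{enumerate}
\item the \emph{perimeter} $P$;
\item the \emph{elastic energy} $\int_{\partial\Omega}\kappa^2\dd s$;
\item the \emph{Marvizi--Melrose invariants} $c_1,c_2,\dots$, which are the coefficients of the expansion $T_q\sim P-\sum_{j\geq1}c_jq^{-2j}$ as $q\to\infty$.
\end{enumerate}
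The first two appear in the heat trace. Marvizi and Melrose \cite{MM} proved in 1982 that the $c_j$ are spectral invariants under a \emph{non-coincidence condition}: an interval $(P-\varepsilon,P)$ should contain no lengths of periodic orbits other than those winding once around the boundary. The condition holds generically, but it cannot be imposed on an unknown domain. Moreover, different orbits of equal length can cancel in the wave trace to any finite order \cite{KV}. Our first result removes the condition.

\begin{theoremL}\label{thm:A}
Any two isospectral ovals have the same Marvizi--Melrose invariants.
\end{theoremL}

We then show that $P$, the elastic energy and $c_1,c_2,c_3$ already single out each ellipse among symmetric ovals. This gives our main theorem.

\begin{theoremL}\label{thm:B}
Let $\mathcal E$ be an ellipse of any eccentricity. Every symmetric oval which is isospectral to $\mathcal E$ is congruent to $\mathcal E$.
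\end{theoremL}

To our knowledge, this is the first uniqueness result for all ellipses in an infinite-dimensional class of domains that involves no closeness, analyticity or genericity assumption. It does not settle the unrestricted problem, since the competitor is assumed to be strictly convex and symmetric. For small eccentricities the theorem of Hezari and Zelditch \cite{HZ22} is stronger.

The plan of the proof has a parallel in the work of Le Floch, Pelayo and V\~u Ng\d{o}c on semitoric systems \cite{LPV}. They use Poisson summation to show that the Fourier transform of the joint spectrum is singular along the periods of the classical system. From this unlabelled set they extract one branch of periods. Its behaviour near the singular set gives a Taylor series, which classifies the system together with a few other invariants. For an oval, the Poisson formula is that of \cite{AM,GM,MM}, the branch is the sequence $(T_q)$, and the Taylor series is $(c_j)$.

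Two further ingredients are needed. First, a single operator superposes unrelated periods, and the billiard of an unknown oval need not be integrable. We separate the periods by means of Yomdin's quantitative Sard theorem \cite{Yo}: the unwanted lengths form such a thin set that they miss almost every $T_q$. Second, no classification theorem is available. In its place we prove an identity, \eqref{eq:identity} below, which reduces Theorem~\ref{thm:B} to two sharp inequalities for periodic functions. In both, the extremal is the Jacobi function $\dn$, which describes the curvature of an ellipse.

Characterizing a domain as an extremal of its spectral invariants is a method that goes back to \cite{Kac,MM,Wa}. The formulas for $c_2$ and $c_3$ that we use are taken from Sorrentino \cite{So}, who showed that the first invariants distinguish ellipses from one another. One of the two inequalities is the variational characterization of dnoidal waves, known in the theory of the cubic Schr\"odinger equation \cite{GLT}; we include a proof. On the dynamical side, central symmetry is also the setting in which Bialy and Mironov \cite{BM} obtained a global Birkhoff-type theorem. They assume a foliation by invariant curves, which the spectrum is not known to provide, and we do not use their result.

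\medskip

One question is left open by our method. Theorem~\ref{thm:A} and the identity \eqref{eq:identity} hold for all ovals. Do the same five invariants determine each ellipse without the symmetry assumption? A positive answer would solve Kac's problem for ellipses in the class of all ovals.

\section{Preliminaries}

Throughout, $\Omega$ is an oval of perimeter $P$, and $s$ is the arclength on $\partial\Omega$.

\subsection{Periodic orbits}

A periodic billiard orbit has \emph{type} $(p,q)$ if it has $q$ reflections and winds $p$ times around the boundary, the orientation being chosen so that $p\leq q/2$. The lengths of the orbits of type $(1,q)$ have a minimum $t_q$ and a maximum $T_q<P$. We set $J_q=[t_q,T_q]$.

\begin{theorem}[{\cite[\S5]{MM}, \cite{So}}]\label{thm:lengths}
As $q\to\infty$, one has $T_q-t_q=\bigO(q^{-\infty})$ and $T_q\sim P-\sum_{j\geq1}c_jq^{-2j}$. Moreover
\[
c_1=\frac{\I_3^3}{4\cdot 3!},\qquad
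c_2=-\frac{\I_3^4\,\I_5}{144\cdot 5!},\qquad
c_3=\frac{\I_3^5\,(14\,\I_5^2-81\,\I_3\I_7)}{25920\cdot 7!},
\]
where, a dot denoting ${\rm d}/{\rm d}s$,
\begin{gather*}
\I_3=\int_{\partial\Omega}\kappa^{2/3}\dd s,\qquad
\I_5=\int_{\partial\Omega}\Big(9\kappa^{4/3}+\frac{8\dot\kappa^2}{\kappa^{8/3}}\Big)\dd s,\\
\I_7=\int_{\partial\Omega}\Big(9\kappa^2+\frac{24\dot\kappa^2}{\kappa^2}+\frac{24\ddot\kappa^2}{\kappa^4}-\frac{144\dot\kappa^2\ddot\kappa}{\kappa^5}+\frac{176\dot\kappa^4}{\kappa^6}\Big)\dd s.
\end{gather*}
\end{theorem}

In \cite{So} these formulas are written for Mather's function $\beta$, which satisfies $\beta(1/q)=-T_q/q$. Since $\I_3>0$, the triple $(c_1,c_2,c_3)$ determines $(\I_3,\I_5,\I_7)$. Since $c_1>0$, the intervals $J_q$ accumulate only at $P$, and there is $c>0$ such that
\begin{equation}\label{eq:gap}
\operatorname{dist}(J_q,J_r)\geq c\,q^{-3}\qquad\text{for $q$ large and all } r\neq q.
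\end{equation}

\subsection{Heat trace and wave trace}

Let $\lambda_1\leq\lambda_2\leq\dots$ be the Dirichlet eigenvalues of $\Omega$. As $t\to0^+$,
\begin{equation}\label{eq:heat}
\sum_j e^{-t\lambda_j}=\frac{|\Omega|}{4\pi t}-\frac{P}{8\sqrt{\pi t}}+\frac16+\frac{\sqrt t}{256\sqrt\pi}\int_{\partial\Omega}\kappa^2\dd s+\bigO(t),
\end{equation}
see \cite{SW,Sm}. The \emph{wave trace} is the distribution $w(t)=\sum_j\cos(t\sqrt{\lambda_j})$. We need two forms of the Poisson formula.

\begin{theorem}[\cite{AM,GM}]\label{thm:poisson}
Every point of $(0,P)$ at which $w$ is singular lies in the closure of the set of lengths of periodic orbits.
\end{theorem}

\begin{theorem}[{\cite[Proposition 6.11]{MM}}]\label{thm:parametrix}
Let $q$ be large enough. Suppose that a neighborhood of $J_q$ contains no length of a periodic orbit of type other than $(1,q)$. Then, near $J_q$ and modulo a smooth function, $w=\operatorname{Re}(e^{i\alpha_q}u_q)$, where $\alpha_q\in\R$ and
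\[
u_q(t)=\int_0^\infty\!\!\int_{\partial\Omega}e^{i\xi(t-\psi_q(s))}a_q(t,s,\xi)\dd s\dd\xi .
\]
Here $\psi_q$ is a smooth function with range $J_q$, and $a_q$ is a classical symbol with leading term $a_q^0(t,s)\,\xi^{1/2}$, $a_q^0>0$.
\end{theorem}

The number $\psi_q(s)$ is the length of the billiard loop with $q$ chords that starts at $s$ and winds once. Marvizi and Melrose compute the contribution of the orbits of type $(1,q)$ for one $q$ at a time. The hypothesis on $J_q$ ensures, by the Poisson relation, that the remaining orbits contribute a smooth function.

\subsection{Critical values}

We call a compact set $\Sigma\subset\R$ \emph{thin} if, for every $\varepsilon>0$, there is a constant $C_\varepsilon$ such that $\Sigma$ can be covered by $C_\varepsilon\eta^{-\varepsilon}$ intervals of length $\eta$, for all $\eta\in(0,1)$. A finite union of thin sets is thin.

\begin{theorem}[\cite{Yo}]\label{thm:yomdin}
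Let $f$ be a real $\mathcal C^\infty$ function on a manifold. The image under $f$ of any compact set of critical points is thin.
\end{theorem}

\subsection{The Lazutkin coordinate}

Let $\Lambda=\I_3$. We parametrize $\partial\Omega$ by $x\in\R/\Lambda\Z$, where ${\rm d}x=\kappa^{2/3}{\rm d}s$, and denote ${\rm d}/{\rm d}x$ by a prime. Set
\[
y=\kappa^{1/3},\qquad v=\log y,\qquad U=y''/y=v''+v'^2 .
\]
Since ${\rm d}s=y^{-2}{\rm d}x$, the function $y$ determines the curvature as a function of arclength. Hence it determines $\Omega$ up to congruence.

\begin{prop}\label{prop:lazutkin}
With integrals over $\R/\Lambda\Z$,
\begin{gather*}
P=\int y^{-2}\dd x,\qquad \int_{\partial\Omega}\kappa^2\dd s=\int y^4\dd x,\qquad \I_5=9\int(y^2+8v'^2)\dd x,\\
\I_7=9\int y^4\dd x+216\int(U^2+y'^2)\dd x .
\end{gather*}
\end{prop}

\begin{proof}
Write $p=v'$. Then $\kappa=y^3$, $\dot\kappa=3y^5p$ and $\ddot\kappa=3y^7(p'+5p^2)$. The first three formulas follow at once. The integrand of $\I_7$ with respect to ${\rm d}x$ is
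\[
9y^4+216y^2p^2+216(p'+5p^2)^2-3888p^2(p'+5p^2)+14256p^4 .
\]
The term $p^2p'$ integrates to zero, and the coefficient of $p^4$ is $5400-19440+14256=216$. Finally $y^2p^2=y'^2$ and $\int(p'^2+p^4)\dd x=\int U^2\dd x$.
\end{proof}

\subsection{Dnoidal functions}\label{sec:dn}

For $k\in(0,1)$, let $k_*=\sqrt{1-k^2}$, and let $K(k)$ and $E(k)$ be the complete elliptic integrals. We recall some classical facts \cite{WW}. For $b>0$, the \emph{dnoidal function} $u(x)=b\dn(bx,k)$ oscillates between $bk_*$ and $b$ with minimal period $\tau=2K(k)/b$. It satisfies
\begin{equation}\label{eq:dn}
u'^2=(b^2-u^2)(u^2-b^2k_*^2),\qquad u''=\omega u-2u^3,\quad \omega=b^2(2-k^2).
\end{equation}
Conversely, every positive, non-constant, periodic solution of an equation $u''=\omega u-2u^3$ is a translate of a dnoidal function. The mean values of $\dn^2$ and $\dn^{-2}$ are $E/K$ and $E/(k_*^2K)$. Therefore
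\begin{equation}\label{eq:fg}
\int_0^\tau u^2\int_0^\tau u^{-2}=\tau^2f(k)^2,\qquad \tau\sqrt\omega=g(k),
\end{equation}
where $f(k)=E/(k_*K)$ and $g(k)=2K\sqrt{2-k^2}$.

\begin{lemma}\label{lem:monotone}
The functions $f$ and $g$ are strictly increasing on $(0,1)$, with $f(0^+)=1$ and $g(0^+)=\pi\sqrt2$.
\end{lemma}

\begin{proof}
The limits follow from $K(0)=E(0)=\pi/2$. Let $\rho=E/K$, which lies in $(k_*^2,1)$. From ${\rm d}E/{\rm d}k=(E-K)/k$ and ${\rm d}K/{\rm d}k=(E-k_*^2K)/(kk_*^2)$ we get
\[
\frac{{\rm d}\log f}{{\rm d}k}=\frac{(1-\rho)(\rho-k_*^2)}{kk_*^2\rho},\qquad
\frac{{\rm d}\log g}{{\rm d}k}=\frac1{kk_*^2}\Big(\rho-\frac{2k_*^2}{1+k_*^2}\Big).
\]
The first derivative is positive, so $f>1$. Thus $\rho>k_*>2k_*^2/(1+k_*^2)$, and the second derivative is positive too.
\end{proof}

Consider now an ellipse of eccentricity $k\in(0,1)$. Let $\theta$ be the angle between the outer normal and the major axis. The curvature is proportional to the cube of the support function, so $y^2=b^2(1-k^2\sin^2\theta)$ with $b=\max y$. Since $\theta'=y$, the function $y$ of the ellipse is
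\begin{equation}\label{eq:ellipse}
y_0(x)=b\dn(bx,k),\qquad\text{with minimal period }\tau=\Lambda/2 .
\end{equation}

\section{Main Result}

To an oval $\Omega$ we attach the vector
\[
\mathbf I(\Omega)=\Big(P,\ \int_{\partial\Omega}\kappa^2\dd s,\ \I_3,\ \I_5,\ \I_7\Big)\in\R^5 .
\]
The following statement contains both theorems of the introduction.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(a)] Let $\Omega$ and $\tilde\Omega$ be isospectral ovals. Then $c_j=\tilde c_j$ for all $j\geq1$, and $\mathbf I(\Omega)=\mathbf I(\tilde\Omega)$.
\item[(b)] Let $\mathcal E$ be an ellipse and $\Omega$ a symmetric oval. If $\mathbf I(\Omega)=\mathbf I(\mathcal E)$, then $\Omega$ is congruent to $\mathcal E$.
\end{enumerate}
\end{theorem}

Part (a) gives Theorem~\ref{thm:A}. Applying (a) with $\tilde\Omega=\mathcal E$, and then (b), gives Theorem~\ref{thm:B}.

\section{Proof of Theorem~\ref{thm:main}}

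The proof has six steps. Steps 1 to 3 establish (a), and Steps 4 to 6 establish (b).

\step{1} We show that, for any oval, the lengths which could interfere with the intervals $J_q$ form a thin set.

\begin{lemma}\label{lem:thin}
There is a thin set $\Sigma$ which contains the length of every periodic orbit of length at most $P$ and of winding number $p\geq2$.
\end{lemma}

\begin{proof}
Fix an orientation of $\partial\Omega$. Let $\ell_i$ be the lengths of the successive chords of an orbit, and let $\varphi_i\in(0,\pi)$ be the angle at which the $i$-th chord leaves the oriented boundary. Since $\kappa>0$, we have $\ell_i\geq C^{-1}\min(\varphi_i,\pi-\varphi_i)$. For small angles, $\varphi_{i+1}=\varphi_i+\bigO(\varphi_i^2)$. Hence we may choose constants $C,\varphi_*>0$, valid for both orientations, such that the following holds. If $\varphi_i\leq\varphi_*$, then
\[
|\log(\varphi_{i+1}/\varphi_i)|\leq C\ell_i,
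\]
and the oriented boundary arc cut off by the $i$-th chord has length at most $\frac32\ell_i$.

Let $\ell_*=C^{-1}\varphi_*e^{-CP}$. Suppose that a periodic orbit of length at most $P$ has a chord shorter than $\ell_*$. For one of the two orientations, this chord has angle at most $\varphi_*e^{-CP}$. Since $\sum\ell_i\leq P$, an induction along one period shows that all the angles are at most $\varphi_*$. The arcs cut off by the chords add up to a positive multiple of $P$, which is then at most $\frac32P$. So the orbit has winding number $1$.

Consequently, the orbits in the statement have all their chords of length at least $\ell_*$, and they have $q\leq P/\ell_*$ reflections. For each such $q$, the perimeter of an inscribed $q$-gon is a smooth function on the open subset of $(\partial\Omega)^q$ where consecutive vertices are distinct. Our orbits belong to the compact set of its critical points with all sides at least $\ell_*$. We take for $\Sigma$ the union, over these finitely many $q$, of the corresponding critical values. It is thin by Theorem~\ref{thm:yomdin}.
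\end{proof}

The set $\Sigma\cup\bigcup_qJ_q$ is closed in $(0,P)$ and contains all the lengths in that interval. By Theorem~\ref{thm:poisson},
\begin{equation}\label{eq:singsupp}
\operatorname{sing\,supp}w\cap(0,P)\subset\Sigma\cup\bigcup_{q\geq2}J_q .
\end{equation}

\step{2} We show that almost every interval $J_q$ is detected by the wave trace.

\begin{lemma}\label{lem:singular}
If $q$ is large enough and $J_q\cap\Sigma=\emptyset$, then $w$ is singular at some point of $J_q$.
\end{lemma}

\begin{proof}
By Step 1 and \eqref{eq:gap}, Theorem~\ref{thm:parametrix} applies. Suppose that $w$ is smooth near $J_q$. The wavefront set of $u_q$ contains only positive frequencies, and that of $\bar u_q$ only negative ones. Hence $u_q$ is smooth near $J_q$.

Let $\chi$ be a cutoff supported in this neighborhood and equal to $1$ near $J_q$. Let $\mu$ be the push-forward by $\psi_q$ of the positive density $a_q^0(\psi_q(s),s)\dd s$. Stationary phase in the variables $(t,\xi)$ gives
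\[
\widehat{\chi u_q}(\zeta)=2\pi\zeta^{1/2}\big(\hat\mu(\zeta)+\bigO(\zeta^{-1})\big),\qquad\zeta\to+\infty .
\]
The left-hand side decays rapidly, and $\mu$ is real. So $\hat\mu(\zeta)=\bigO(|\zeta|^{-1})$, and $\mu$ has a density in $L^2$. By the Cauchy--Schwarz inequality, $\mu([T_q-\eta,T_q])=o(\eta^{1/2})$ as $\eta\to0$.

On the other hand, $\psi_q(s)\geq T_q-C(s-s_0)^2$ near a point $s_0$ where $\psi_q$ is maximal. Hence $\mu([T_q-\eta,T_q])$ is at least a positive constant times $\eta^{1/2}$, a contradiction.
\end{proof}

The end of this argument is a simple case of Soga's theorem \cite{Soga}, which plays the same role in \cite{MM,HZ22}.

Now let $\tilde\Omega$ be an oval isospectral to $\Omega$; we mark its objects with a tilde. Then $\tilde w=w$. By \eqref{eq:heat}, the two ovals have the same perimeter and the same elastic energy. Call $q$ \emph{good} if $J_q$ is disjoint from the thin set $\Sigma\cup\tilde\Sigma$.

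For large $Q$, cover $\Sigma\cup\tilde\Sigma$ by $\bigO(Q^{1/2})$ intervals of length $\frac c2Q^{-3}$. By \eqref{eq:gap}, each of them meets at most one $J_q$ with $q$ large and $q\leq Q$. So only $\bigO(Q^{1/2})$ integers $q\leq Q$ fail to be good. In particular, there are infinitely many pairs $q,q+1$ of consecutive good integers.

\step{3} We recover the label $q$ of a singularity, and finish the proof of (a).

Let $q$ be good and large. By Lemma~\ref{lem:singular}, $w$ is singular at a point $z_q\in J_q$, and $z_q\notin\tilde\Sigma$. By \eqref{eq:singsupp} applied to $\tilde\Omega$, we have $z_q\in\tilde J_{n(q)}$ for some integer $n(q)$. Since $z_q\to P$, we have $n(q)\to\infty$. Theorem~\ref{thm:lengths} gives
\[
\frac{c_1}{q^2}\big(1+\bigO(q^{-2})\big)=P-z_q=\frac{\tilde c_1}{n(q)^2}\big(1+\bigO(n(q)^{-2})\big).
\]
Therefore
\[
n(q)=\sigma q+\bigO(q^{-1}),\qquad\sigma=\sqrt{\tilde c_1/c_1}.
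\]
Along pairs of consecutive good integers, the integer $n(q+1)-n(q)$ tends to $\sigma$. So $\sigma$ is a positive integer. Exchanging the two ovals shows that $1/\sigma$ is also an integer, and thus $\sigma=1$.

It follows that $n(q)=q$ for all large good $q$. For these $q$ the intervals $J_q$ and $\tilde J_q$ intersect, so $T_q-\tilde T_q=\bigO(q^{-\infty})$ along an infinite sequence. The two asymptotic expansions must then coincide, that is, $c_j=\tilde c_j$ for all $j$. By Theorem~\ref{thm:lengths}, the integrals $\I_3,\I_5,\I_7$ coincide as well. This proves (a).

\step{4} We turn to (b), and derive an identity which does not use the symmetry of $\Omega$.

If $\mathcal E$ is a disc, then $P\int\kappa^2\dd s=4\pi^2$ for both domains. By the equality case of the Cauchy--Schwarz inequality, $\Omega$ is a disc of the same radius. From now on, $\mathcal E$ has eccentricity $k\in(0,1)$.

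The two domains have the same $\Lambda=\I_3$. So the function $y$ of $\Omega$ and the function $y_0$ of \eqref{eq:ellipse} are defined on the same circle $\R/\Lambda\Z$. Let $\omega=b^2(2-k^2)>0$, and set
\[
M=\int y^2\dd x,\qquad G=\int y'^2\dd x,\qquad V=\int v'^2\dd x .
\]
For any functional, we write $\delta$ for its value at $y$ minus its value at $y_0$. By Proposition~\ref{prop:lazutkin}, the hypothesis $\mathbf I(\Omega)=\mathbf I(\mathcal E)$ says that
\begin{equation}\label{eq:constraints}
\delta\!\int y^{-2}=0,\qquad\delta\!\int y^4=0,\qquad\delta M+8\,\delta V=0,\qquad\delta\!\int U^2+\delta G=0 .
\end{equation}

Since $\int U=V$ and $\int Uy^2=-G$, we have
\[
\int(U+2y^2-\omega)^2=\int U^2-4G+4\int y^4-2\omega V-4\omega M+\omega^2\Lambda .
\]
By \eqref{eq:dn}, the left-hand side vanishes for $y_0$. Subtracting, and using \eqref{eq:constraints}, we find that for $y$ it equals $-5\,\delta G-\frac{15}4\omega\,\delta M$. In other words,
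\begin{equation}\label{eq:identity}
\int\Big(\frac{y''}{y}+2y^2-\omega\Big)^2\dd x+5\,\delta(G+\omega M)+\frac{5\omega}{4}\,(-\delta M)=0 .
\end{equation}
It remains to show that, when $\Omega$ is symmetric, each of the three terms is non-negative.

\step{5} We prove two extremal properties of $y_0$. In this step all functions have period $\tau=\Lambda/2$, and integrals are over $\R/\tau\Z$.

We shall use the following observation several times. If a non-constant function $u$ has period $\tau/j$ with $j\geq2$, then $u(x/j)$ has period $\tau$, the same distribution of values as $u$, and a strictly smaller Dirichlet integral.

\begin{lemma}\label{lem:nls}
Let $Y>0$ be smooth, with $\int Y^4=\int y_0^4$. Then
\[
\int(Y'^2+\omega Y^2)\geq\int(y_0'^2+\omega y_0^2),
\]
and equality holds only if $Y$ is a translate of $y_0$.
\end{lemma}

\begin{proof}
The quotient $\int(u'^2+\omega u^2)\big/\big(\int u^4\big)^{1/2}$ attains its minimum on $H^1\setminus\{0\}$, because $H^1$ embeds compactly in $L^4$. Replacing $u$ by $|u|$, we see that there are non-negative minimizers. It suffices to show that each of them is a multiple of a translate of $y_0$.

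Let $u$ be one. After multiplication by a constant, it solves $u''=\omega u-2u^3$. A zero of $u$ would be a double zero, so $u>0$ by uniqueness for this equation.

Suppose that $u$ is constant, so that $u^2=\omega/2$. The second variation in the direction $\cos(2\pi x/\tau)$ has the sign of
\[
(2\pi/\tau)^2+\omega-6u^2=(2\pi/\tau)^2-2\omega .
\]
This is negative, because $\tau\sqrt\omega=g(k)>\pi\sqrt2$ by \eqref{eq:fg} and Lemma~\ref{lem:monotone}. So $u$ is not constant, and by the observation above its minimal period is $\tau$.

By Section~\ref{sec:dn}, $u$ is a translate of a dnoidal function, whose modulus $l$ satisfies $g(l)=\tau\sqrt\omega=g(k)$. Lemma~\ref{lem:monotone} gives $l=k$. A dnoidal function is determined by its modulus and its minimal period, so $u$ is a translate of $y_0$.
\end{proof}

\begin{lemma}\label{lem:sinh}
Let $Y>0$ be smooth, with $\int Y^2\int Y^{-2}>\int y_0^2\int y_0^{-2}$. Then
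\[
\int(Y'/Y)^2>\int(y_0'/y_0)^2 .
\]
\end{lemma}

\begin{proof}
Let $\Pi(\phi)=\int e^{2\phi}\int e^{-2\phi}$ and $\Pi_0=\Pi(\log y_0)=\tau^2f(k)^2>\tau^2$. We minimize $\int\phi'^2$ over the functions $\phi\in H^1$, taken modulo constants, which satisfy $\Pi(\phi)\geq\Pi_0$. A minimizer exists by the Poincar\'e inequality and the compactness of $H^1\subset\mathcal C^0$.

Let $\phi$ be any minimizer. It is not constant, since $\Pi_0>\tau^2$. It satisfies $\Pi(\phi)=\Pi_0$, since otherwise we could multiply it by a number slightly less than $1$. By the observation above, its minimal period is $\tau$.

The differential of $\Pi$ does not vanish at a non-constant function. Hence there is $\lambda\in\R$ such that
\[
-\phi''=\lambda\Big(\frac{e^{2\phi}}{\int e^{2\phi}}-\frac{e^{-2\phi}}{\int e^{-2\phi}}\Big).
\]
Multiplying by $\phi$ and integrating gives $\int\phi'^2=\lambda\,(h'(2)-h'(-2))$, where $h(r)=\log\int e^{r\phi}$. The function $h$ is strictly convex, so $\lambda>0$.

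After adding a constant to $\phi$, the equation becomes $\phi''=-e^{2\phi}+\gamma e^{-2\phi}$ with $\gamma>0$. It has the first integral $\phi'^2=\omega_1-e^{2\phi}-\gamma e^{-2\phi}$, for some constant $\omega_1$. Therefore $u=e^\phi$ satisfies
\[
u''=u\,(\phi''+\phi'^2)=\omega_1u-2u^3 .
\]
So $u$ is a translate of a dnoidal function with minimal period $\tau$. By \eqref{eq:fg}, its modulus $l$ satisfies $\tau^2f(l)^2=\Pi_0$. Lemma~\ref{lem:monotone} gives $l=k$, and $u$ is a translate of $y_0$.

Thus the minimum is $\int(y_0'/y_0)^2$, and it is attained only where $\Pi=\Pi_0$. The function $\log Y$ is admissible and has $\Pi(\log Y)>\Pi_0$, so it is not a minimizer.
\end{proof}

\step{6} We now use the symmetry of $\Omega$ and conclude.

If $\Omega$ is invariant under a rotation of infinite order, it is a disc. So in all cases it is invariant under a rotation of some finite order $j\geq2$, and $y$ has period $\Lambda/j$. The function $Y(x)=y(2x/j)$ has period $\tau$. On $\R/\Lambda\Z$ it has the same distribution of values as $y$, and
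\begin{equation}\label{eq:stretch}
G(Y)=\frac4{j^2}\,G(y)\leq G(y),\qquad V(Y)=\frac4{j^2}\,V(y)\leq V(y).
\end{equation}

By \eqref{eq:constraints}, $\int Y^4=\int y_0^4$. Lemma~\ref{lem:nls} and \eqref{eq:stretch} then give
\begin{equation}\label{eq:first}
\delta(G+\omega M)\geq0 .
\end{equation}

Suppose next that $\delta M>0$. Since $\delta\int y^{-2}=0$, the function $Y$ satisfies the hypothesis of Lemma~\ref{lem:sinh}. With \eqref{eq:stretch} this yields $\delta V>0$, which contradicts $\delta M+8\,\delta V=0$. Hence $\delta M\leq0$.

The three terms of \eqref{eq:identity} are therefore non-negative, and so they all vanish. In particular, equality holds in \eqref{eq:first}. This forces equality in Lemma~\ref{lem:nls}, so $Y$ is a translate of $y_0$. It also forces $G(Y)=G(y)$, and since $G(Y)>0$ we get $j=2$. Thus $y=Y$ is a translate of $y_0$, and $\Omega$ is congruent to $\mathcal E$. This proves (b).\qed

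\begin{remark}
Step 6 is the only place where the symmetry of $\Omega$ is used. Lemmas~\ref{lem:nls} and~\ref{lem:sinh} are false for functions which are only $\Lambda$-periodic, as one sees from $y_0(x/2)$ and its small perturbations. To treat a general oval, one would have to use the condition $\int e^{i\theta}y^{-2}\dd x=0$, which expresses that the boundary closes up. We do not know whether this condition, together with \eqref{eq:constraints}, forces $y$ to be a translate of $y_0$.
\end{remark}

\end{document}
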